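\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newcommand{\CC}{\mathcal C}\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}\newcommand{\BR}{\mathbb R}
\newcommand{\BT}{\mathbb T}\newcommand{\BV}{\mathbb V}
\newcommand{\ee}{\mathbf e}\newcommand{\zz}{\mathbf z}
\newcommand{\bA}{\mathbf A}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\SMod}{SMod}
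\DeclareMathOperator{\SL}{SL}

\begin{document}
\title{Permutation gauging and the twisted/untwisted correspondence in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any modular fusion category $\CC$ and any permutation group $G\le S_m$, we construct a $G$-crossed braided extension of $\CC^{\boxtimes m}$ from branched covers. It depends on a central charge modulo $24$, and can be chosen unitary when $\CC$ is unitary. In every genus, the mapping class group representations of the gauged category are those of $\CC$ on covering surfaces. We also identify the balanced superelliptic representation of Liu and Ruan as the restriction of a representation of the full mapping class group. As applications, we prove Bantay's formula for the gauged modular data, and show that the representation category of a permutation orbifold of a completely rational conformal net is determined by that of the net and by its central charge modulo $24$.
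\end{abstract}
\maketitle

\section{Introduction}

The reconstruction program asks whether every unitary modular fusion category comes from a conformal field theory. If it does, each construction of conformal field theory has a categorical version. For permutation orbifolds this version is permutation gauging: one extends $\CC^{\boxtimes m}$ to a $G$-crossed braided category, for $G\le S_m$, and then equivariantizes \cite{Mug05,CGPW}. On the field theory side, the twisted sectors are governed by the original theory on branched covers \cite{Ban98,Ban02,LX04,KLX,Gui}. This is the twisted/untwisted correspondence.

On the categorical side, Gannon and Jones \cite{GJ} proved that permutation extensions exist. Their obstruction-theoretic proof does not single out an extension or address spherical structures. Barmeier and Schweigert \cite{BS} had earlier pulled a modular functor back along covers. They obtained a weakly rigid category, and proved rigidity for $S_2$; see \cite{EP} for recent general results on rigidity. Fusion rules of permutation extensions are computed in \cite{BJ,Del}.

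Liu and Ruan \cite{LR24} constructed the gauging for $S_2$, with its unitary structure and modular data. As a step towards cyclic groups of order $m>2$, they defined in \cite{LR26} braiding operators on the configuration spaces $Conf(\CC)_{m,n}$ of the Jones--Wassermann subfactors of \cite{LX19}. Their main theorem says that, for unitary $\CC$, these operators give a projective representation of the balanced superelliptic mapping class group $\SMod(\Sigma_{(m-1)(n-1)})$. This concerns parity-compatible braids on a sphere, a cyclic group, and one twisted sector together with its dual.

We remove these restrictions. For every $\CC$ and $G$ we construct the whole crossed braided category, in which each braid acts by the Reshetikhin--Turaev (RT) operator of its lift to a branched cover (Theorem \ref{thm:crossed}). We then express the RT theory of the gauged category, on closed $3$-manifolds and on surfaces of every genus, through the RT theory of $\CC$ on covers (Theorem \ref{thm:genus}). The representation of \cite{LR26} turns out to be the restriction of the RT representation of the full mapping class group (Theorem \ref{thm:conf}). Genus one gives the modular data of the gauging (Theorem \ref{thm:data}).

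Finally, we prove that our category is the one that occurs in conformal field theory. M\"uger \cite[Appendix 5]{Tur10} conjectured that the representation category of a permutation orbifold of a completely rational net $\NN$ depends only on $\Rep\NN$ and $G$. This is false \cite{Bis,EG}, but Evans and Gannon \cite{EG} showed that for holomorphic nets the central charge modulo $24$ is the only further datum. Theorem \ref{thm:nets} proves this for all completely rational nets, and identifies the category. We do not treat non-semisimple categories or vertex operator algebras.

Several of the ideas used here are due to others. Pulling back along covers comes from \cite{BS}, and summing over bundles from \cite{DW,SW}. We use the universal construction of \cite{BHMV} and the calculus of $G$-tangles of \cite{Tur10}. To make the coherence axioms hold exactly, we cancel the anomaly by a gravitational Chern--Simons term, as in \cite{Wit,Ati}; compare \cite{FST} for the role of $c$ modulo $24$. Nakaoka stability is used as in \cite{EG,GJ}.

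Section 2 sets up an anomaly-free form of RT theory. Section 3 constructs the crossed braided category. Section 4 proves the correspondence in all genera and treats the configuration spaces. Section 5 contains the applications.

\section{Preliminaries}

We refer to \cite{Tur94} for RT theory and to \cite{DGNO,Tur10} for crossed braided categories. Manifolds are compact, smooth and oriented, and corners are smoothed.

\subsection{Notations}
\begin{itemize}
\item $\CC$ is a modular fusion category over $\BC$, not necessarily unitary, with dimensions $d_x$ and twists $\theta_x=e^{2\pi i\Delta_x}$, $\Delta_x\in\BR$, for $x\in\Irr\CC$.
\item $\mu=\sum d_x^2$, $p^\pm=\sum\theta_x^{\pm1}d_x^2$, and $\Omega=\sum d_x\,x$ is the Kirby colour.
\item A real number $c$ is \emph{admissible} if $e^{2\pi ic/4}=p^+/p^-$. Such numbers exist because $p^+/p^-$ is a root of unity, and they form six classes modulo $24$. We fix one.
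\item $\ee(s)=e^{2\pi ics/24}$, $\eta=\ee(3)$ and $\delta=p^+/\eta$. Thus $\delta^2=\mu$. For unitary $\CC$, three of the six classes give $\delta>0$.
\item $\ev_\CC$ is the evaluation of ribbon graphs in $S^3$, and $S_{xy}$ is its value on the Hopf link. If $M$ is obtained by surgery on $L\subset S^3$, then
\begin{equation}\label{eq:tau}
\tau_\CC(M,\Gamma)=\delta^{-1-|L|}\eta^{-\sign L}\ev_\CC(L(\Omega)\cup\Gamma).
\end{equation}
This is extended multiplicatively to disjoint unions.
\item $G\le S_m$. For a principal $G$-bundle $P$, the associated $m$-fold cover is $\wt P=P\times_G\{1,\dots,m\}$.
\end{itemize}

\subsection{Connections and state spaces}
A \emph{connection} means a connection on the tangent bundle. For a closed $3$-manifold $M=\partial W$ with connection $\nabla$, put
\[
\sigma(M,\nabla)=3\sign W-\int_Wp_1,
\]
where the Pontryagin form is that of any connection on $W$ extending the product connection on a collar. By the signature theorem and Novikov additivity, $\sigma$ is well defined. It changes sign with the orientation, so it vanishes if $(M,\nabla)$ has an orientation-reversing symmetry.

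If $\nabla$ and $\nabla'$ agree near $\partial M$, put $\cs(\nabla,\nabla')=-\int_{M\times[0,1]}p_1$, using the linear interpolation. This number is additive under successive changes. It is an integral over the region where the two connections differ, so it is multiplied by $m$ in an $m$-fold cover of that region. For closed $M$ it equals $\sigma(M,\nabla')-\sigma(M,\nabla)$. Define
\[
\langle M,\nabla,\Gamma\rangle_\CC=\ee(\sigma(M,\nabla))\,\tau_\CC(M,\Gamma).
\]

Let $\Sigma$ be a closed surface with coloured framed points and a germ of a connection on $\Sigma\times\BR$. Let $V(\Sigma)$ be the span of the triples $(N,\nabla,\Gamma)$ bounding $\Sigma$, modulo the combinations that give zero when glued to any triple bounding $-\Sigma$. The pairing of $V(\Sigma)$ with $V(-\Sigma)$ is nondegenerate by definition. A relation in $V(\Sigma)$ remains valid inside any larger manifold.

\begin{lem}\label{lem:V}
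\begin{enumerate}
\item For any connected $(N,\nabla)$ bounding $\Sigma$, the ribbon graphs in $N$ span $V(\Sigma)$.
\item $V(\Sigma)$ is isomorphic to the RT space of $\Sigma$. The class of any $(N,\nabla,\Gamma)$ corresponds to the RT vector of $(N,\Gamma)$ times a nonzero scalar independent of $\Gamma$.
\item If $\CC$ is unitary, $\delta>0$ and the germ is a product, then gluing to mirror images defines a positive definite Hermitian form on $V(\Sigma)$.
\end{enumerate}
\end{lem}

\begin{proof}
We follow \cite{BHMV}. Let $M_K$ be obtained from a closed $M$ by surgery on a knot $K$, replacing a solid torus $H$ by $H'$. Let $W_K$ be the trace of the surgery. By \eqref{eq:tau},
\[
\tau_\CC(M_K,\Gamma)=\delta^{-1}\eta^{-\sign W_K}\tau_\CC(M,\Gamma\cup K(\Omega)).
\]
If the connections agree outside the solid tori, then
\begin{equation}\label{eq:sigma}
\sigma(M_K)-\sigma(M)=3\sign W_K-s,
\end{equation}
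where $s$ depends only on $H$ and $H'$ with their connections. The signatures cancel, so $H'$ and $(H,K(\Omega))$ define proportional vectors. Likewise, surgery on two points multiplies $\tau_\CC$ by $\delta$ and has a trace of signature zero, so it rescales a vector. So does a change of connection. Any manifold bounding $\Sigma$ can be turned into $(N,\nabla)$ by these moves. This proves (1).

The same argument shows that graphs in a connected $N$ span the RT space, since RT theory is nondegenerate \cite[Ch.~IV]{Tur94}. For fixed manifolds with connection on the two sides of $\Sigma$, our pairing of graphs is a fixed nonzero multiple of the RT pairing. This gives (2). For (3), use graphs in a fixed union of handlebodies. Its double has $\sigma=0$, so the form is the positive one of \cite[\S IV.11]{Tur94}.
\end{proof}

In particular, mapping cylinders act by the RT operators up to scalars.

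\subsection{Solid tori}
Let $D$ be the disc with the Levi-Civita connection of an $O(2)$-invariant metric that is a flat cylinder near $\partial D$. Identify $\partial(D\times S^1)$ with the flat torus $\BT=\BR^2/\BZ^2$. Here $e_1$ is the meridian, $e_2$ is the longitude, and $e_1+e_2$ has framing $+1$. Colouring the core by $x\in\Irr\CC$ gives a basis $v_x$ of $V(\BT)$.

Affine maps preserve the flat connection, so $\SL_2(\BZ)$ acts linearly on $V(\BT)$. Translations act trivially, since they extend over $D\times S^1$. Let $\mathsf T$ fix $e_1$ and send $e_2$ to $e_1+e_2$. For $t\in\BR$, let $H_t$ be the mapping torus of a rotation of $D$, with its locally product connection and with boundary identified affinely with $\BT$ so that the meridian is $e_1$ and the interval direction is $e_2+te_1$.

\begin{lem}\label{lem:torus}
The manifold $H_t$, with core coloured by $x$ and framed by $e_2$, represents $\ee(-t)v_x$. Moreover $\mathsf Tv_x=\theta_x\ee(-1)v_x$, and the two quarter turns act by $(S_{xy}/\delta)$ and its inverse.
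\end{lem}

\begin{proof}
The manifolds $H_s$, for $s$ between $0$ and $t$, form a $D$-bundle of constant curvature over an annulus. The tangent bundle of its total space is the sum of the vertical plane bundle and a flat bundle. Hence $p_1$ is the square of the vertical Euler form; the flat collar contributes nothing. This Euler form vanishes near $\partial D$ and has integral $1$ on each fibre, so it is a Thom form. For $t=1$, the integral of its square is the self-intersection of the zero section relative to the framings $e_2$ and $e_1+e_2$, which is $1$. The integral is linear in $t$, so $\cs=-t$.

This proves the first claim, and $t=1$ gives the formula for $\mathsf T$. Two copies of $D\times S^1$ glue to $S^2\times S^1$ or, after a quarter turn, to $S^3$. In both cases a reflection of $D$ shows that $\sigma=0$. This gives the last claim.
\end{proof}

\section{Braiding structures on branched covers}

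In this section we colour ribbon graphs by branching data, and obtain the permutation extension as a category of such graphs.

\subsection{Defects and $G$-graphs}
\begin{defn}
A \emph{defect} $A$ is an isomorphism class of the following data: a principal $G$-bundle $Q$ on $\partial D$, a point $q\in Q$ over $1\in\partial D$, and, for each component of $\wt Q$, an object of $\CC$ and a point of that component over $1$. Its \emph{degree} $g$ is the monodromy at $q$. The group $G$ acts by changing $q$, and $hA$ has degree $hgh^{-1}$.
\end{defn}

The components of $\wt Q$ correspond to the cycles of $g$. Cap each of them by a copy of $D$. The connections match, because a cover of a flat collar is affinely isomorphic to a flat collar. Colour the centre of each cap by the given object, and frame it towards the given point. Call the resulting surface $\wt D_A$. A defect is \emph{simple} if all its colours are simple. We then write $A=(g,x)$, where $x$ assigns a simple object to each cycle.

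\begin{defn}
A \emph{$G$-graph} $\Gamma$ in a connected $3$-manifold $M$ is a ribbon graph with a regular neighbourhood $B$, together with:
\begin{itemize}
\item a connection on $B$, and a principal $G$-bundle $Q$ on the lateral boundary of $B$ (the part not in $\partial M$);
\item a \emph{filling} $\wt B$. This is a $3$-manifold with a connection and a $\CC$-coloured ribbon graph. Its lateral collar is identified with the cover, given by $\wt Q$, of the lateral collar of $B$, compatibly with the connections.
\end{itemize}
Along each strand these data must be the product of an interval with $(D,Q,\wt D_A)$ for some defect $A$. Over a coupon they are arbitrary. Each end on $\partial M$ is identified with a signed defect.

A \emph{lift} $P$ of $\Gamma$ is an extension of $Q$ to a principal $G$-bundle on the closure of $M\setminus B$, with a point chosen over a base point of $M\setminus B$, up to isomorphism.
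\end{defn}

A lift gives a $3$-manifold $\wt M=\wt P\cup\wt B$ containing a $\CC$-coloured graph. Fix a connection $\nabla$ on $M$ that agrees with the one on $B$ near the ends of $\Gamma$. Choose $\nabla'$ equal to $\nabla$ near $\partial M$ and to the given connection on $B$. It induces a connection $\wt\nabla'$ on $\wt M$. Put
\begin{equation}\label{eq:nu}
\nu(M,\nabla,\Gamma,P)=\ee\bigl(-m\cs(\nabla,\nabla')\bigr)\,[\wt M,\wt\nabla']\ \in V(\partial\wt M).
\end{equation}

\begin{lem}\label{lem:nu}
The vector $\nu$ is independent of $\nabla'$ and compatible with gluing. It is unchanged by isotopies of $(\Gamma,P)$ relative to $\partial M$, and by changing the connection on the interval factor of a strand. Replacing $\nabla$ by $\nabla_1$ multiplies it by $\ee(m\cs(\nabla,\nabla_1))$.
\end{lem}

\begin{proof}
Two choices of $\nabla'$ differ only outside $B$, where $\wt M\to M$ is an $m$-fold cover. Hence the two factors in \eqref{eq:nu} change by inverse scalars. The gluing and rescaling statements follow from the additivity of $\cs$. For a diffeomorphism $f$ that is the identity near $\partial M$, we have $\cs(\nabla,f_*\nabla)=0$: close up $M$ and use the invariance of $\sigma$. This gives isotopy invariance. Finally, varying the connection on the interval factor gives a sum of connections pulled back from surfaces, both in $B$ and in $\wt B$. The Pontryagin form of such a sum vanishes.
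\end{proof}

For closed $M$, the number $\nu^0=\ee(-m\sigma(M,\nabla))\,\nu$ therefore does not depend on $\nabla$.

\begin{lem}\label{lem:fill}
Suppose that $\Gamma$ is connected and has a coupon, and that $M\setminus B$ is a collar of $\partial M\setminus B$. Fix the bundles $Q$ and $P$. Then $V(\partial\wt M)$ is spanned by the vectors $\nu$ obtained by varying the fillings of the coupons and giving simple colours to the internal strands.
\end{lem}

\begin{proof}
Choose connected fillings for the coupons. Then $\wt M$ is connected, so graphs in $\wt M$ span by Lemma \ref{lem:V}(1). Push such a graph off the collar into $\wt B$, and make it vertical in each cylinder $D\times I$ lying over a strand. In each internal cylinder, decompose the identity of the tensor product of the colours into simple objects. Push the resulting coupons into the fillings of the coupons of $\Gamma$.
\end{proof}

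\subsection{The crossed braided category}
Let $\bA=(A_1^{\pm},\dots,A_k^{\pm})$ be a sequence of signed defects, placed along a line in a square. It determines a based $G$-bundle on the complement of the $k$ discs: parallel transport along straight paths from a base point in front gives the points $q$. The degree of $\bA$ is the ordered product of the $g_i^{\pm1}$.

A \emph{diagram} from $\bA$ to $\bA'$ is a $G$-graph in the cube, with a lift that restricts to these based bundles on the top and bottom. Diagrams exist exactly when the degrees agree. The surface $\Sigma(\bA,\bA')=\partial\wt M$ is a branched cover of $S^2$ depending only on $\bA$ and $\bA'$. Define $\Hom(\bA,\bA')$ as the span of the diagrams modulo the kernel of $\nu$. By Lemma \ref{lem:fill}, applied to a graph with one coupon,
\begin{equation}\label{eq:hom}
\nu:\Hom(\bA,\bA')\xrightarrow{\ \cong\ }V(\Sigma(\bA,\bA')).
\end{equation}
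Stacking and juxtaposition are well defined, because relations in $V$ persist in larger manifolds. Let $\DD=\DD(\CC,c,G)$ be the completion of this monoidal category under direct sums and idempotents.

\begin{Thm}\label{thm:crossed}
\begin{enumerate}
\item $\DD$ is a faithfully graded spherical $G$-crossed braided fusion category. Its neutral component is $\CC^{\boxtimes m}$ with the standard permutation action. If $g$ has $r$ cycles, the simple objects of degree $g$ are the $(g,x)$, and
\[
d_{(g,x)}=\delta^{m-r}\prod_{\text{cycles }o}d_{x_o}.
\]
\item For defects $A_1,\dots,A_k$ of total degree $1$, the space $\Hom(\mathbf 1,A_1\otimes\dots\otimes A_k)$ is the RT space of the corresponding branched cover of $S^2$. Every braid acts through the crossed braiding, up to a scalar, by the RT operator of its lift.
\item If $\CC$ is unitary and $\delta>0$, then $\DD$ is unitary.
\item $\DD(\CC,c,G)$ is the restriction of $\DD(\CC,c,S_m)$ to $G$. For $a+b=m$, there is an equivalence
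\[
\DD(\CC,c,S_a\times S_b)\simeq\DD(\CC,c,S_a)\boxtimes\DD(\CC,c,S_b)
\]
compatible with the neutral components and the actions on them.
\end{enumerate}
\end{Thm}

\begin{proof}
(1) Cups and caps give duals. A crossing has a unique lift with given source, and gives a morphism $A\otimes A'\to gA'\otimes A$, where $g=\deg A$. The group $G$ acts on diagrams by changing the base point of the lift. This does not change $\wt M$, so it preserves the kernel of $\nu$. Each axiom of a strict pivotal $G$-crossed braided category equates two isotopic diagrams, exactly as for $G$-tangles \cite[Ch.~VI]{Tur10}. By Lemma \ref{lem:nu}, the axioms hold with no scalar correction.

By \eqref{eq:hom}, $\End(\mathbf 1)$ is the space of $m$ disjoint spheres, so it is $\BC$. The empty diagram has $\nu^0=\delta^{-m}$ in $S^3$. Hence a closed diagram equals the scalar
\begin{equation}\label{eq:closed}
\delta^m\nu^0(S^3,\Gamma,P).
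\end{equation}
Left and right closures are isotopic in $S^3$, so the category is spherical.

For simple defects $(g,x)$ and $(g,y)$, the surface in \eqref{eq:hom} consists of $r$ spheres with two points each. Thus the Hom space is $\bigotimes_o\Hom(x_o,y_o)$. For any $\bA$ of degree $g$, apply Lemma \ref{lem:fill} to two coupons joined by one strand of degree $g$. It shows that $\mathrm{id}_{\bA}$ is a sum of morphisms factoring through simple defects. Hence $\DD$ is semisimple, with the stated simple objects. The cover branched over a $0$-framed unknot consists of $r$ copies of $S^3$, each containing an unknot. With the connections from the proof of Lemma \ref{lem:torus}, all values of $\sigma$ vanish. So \eqref{eq:closed} gives the dimensions.

Consider diagrams with trivial bundles and filling $B\times\{1,\dots,m\}$. For these, $\nu$ is the class of $m$ copies of the cube with connection $\nabla$, each containing a ribbon graph. They therefore define a ribbon functor $\CC^{\boxtimes m}\to\DD_1$, whose tensor structure is given by identity coupons. It is an equivalence by the preceding paragraph. Changing the base point renumbers the sheets, so the functor is strictly equivariant.

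(2) The first claim is \eqref{eq:hom}. Composing with a braid glues on the cover of $S^2\times I$ branched along that braid. This cover is the mapping cylinder of the lifted homeomorphism. Now apply Lemma \ref{lem:V}(2).

(3) Define $f^\dagger$ by reflecting the cube in a horizontal plane and replacing the filling by its mirror image, with adjoint coupons. Reflection conjugates the closed invariants, so $\dagger$ is well defined. It commutes with $\otimes$ and with $G$, exchanges cups and caps, and inverts crossings. The closure of $f^\dagger f$ is the double of $f$. By \eqref{eq:closed}, its value is $\delta^m\|\nu(f)\|^2$ for the form of Lemma \ref{lem:V}(3). This is positive for $f\ne0$.

(4) The first claim follows from \eqref{eq:hom}. For the second, turn diagrams for $S_a$ and $S_b$ into diagrams for $S_a\times S_b$ by adding empty trivial sheets, and superimpose them. The cover of the superposition is the disjoint union of the two covers, and $\nu$ is the tensor product of the two vectors. In particular, strands of the two kinds pass freely through each other. We obtain a functor of crossed braided categories that is the identity on the neutral components and their actions. By rigidity it is fully faithful, and by (1) it is bijective on simple objects.
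\end{proof}

\section{The gauged category and its mapping class group representations}

Put $\GG=\GG(\CC,c,G)=\DD^G$. This ribbon category is modular, because $\DD$ is faithfully graded and $\DD_1$ is nondegenerate \cite[Prop.~4.56]{DGNO}. Its global dimension is $|G|^2\mu^m$, and we put $\delta_\GG=|G|\delta^m$. It is unitary when $\DD$ is \cite{CGPW}. In this section we compute its RT theory.

\subsection{Summing over lifts}
For a defect $A$, let $\Ind A=\bigoplus_{h\in G}hA\in\GG$. By adjunction, every simple object of $\GG$ is a summand of $\Ind A$ for some simple $A$.

Let $\Gamma$ be a $G$-graph in the cube. In a lift of $\Gamma$, the base point transported to an end $A$ differs from $q$ by an element $h\in G$. So the lift is a diagram with end $hA$. Let $\Phi(\Gamma)$ be the sum of all lifts, viewed as a matrix between tensor products of the objects $\Ind A$ and their duals.

\begin{lem}\label{lem:Phi}
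After linear extension, $\Phi$ is a full ribbon functor from $G$-graphs to $\GG$.
\end{lem}

\begin{proof}
Changing the base point permutes the lifts, so $\Phi(\Gamma)$ is equivariant. Based bundles on a connected space have no automorphisms. Hence the lifts of a composite are the pairs of lifts that match in the middle, and the lifts of a juxtaposition are all pairs of lifts. The lifts of a cup, cap or crossing are exactly the entries of the corresponding morphism of $\DD^G$.

Every equivariant matrix is a combination of $G$-averages of matrices with one entry. We may take this entry to be a diagram with one coupon. The underlying $G$-graph then has exactly $|G|$ lifts, namely the translates of that diagram. This proves fullness.
\end{proof}

For closed connected $M$, put
\[
Z(M,\nabla,\Gamma)=\frac1{|G|}\sum_P\nu(M,\nabla,\Gamma,P),\qquad Z^0=\ee(-m\sigma(M,\nabla))\,Z .
\]
Now let $\Sigma$ be a closed connected surface with a germ of a connection, marked by signed defects $A_1,\dots,A_k$, where $k\ge0$. Define its lifts $P$ as for $G$-graphs. Each lift gives a branched cover $\wt\Sigma_P$. Put
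\[
\BV(\Sigma)=\Bigl(\bigoplus_PV(\wt\Sigma_P)\Bigr)^G,
\]
where $G$ acts by changing the base point. Pair $\BV(\Sigma)$ with $\BV(-\Sigma)$ by $|G|^{-1}$ times the sum of the pairings of the summands. This pairing is nondegenerate.

A $G$-graph in a connected $N$ bounding $\Sigma$ gives a vector $\zz(N,\nabla,\Gamma)=\sum_P\nu\in\BV(\Sigma)$. Lifts glue uniquely along $\Sigma$, so the pairing of two such vectors is $Z$ of the glued manifold.

In particular, $Z$ and $\zz$ depend on the part of $\Gamma$ inside a ball only through its image under $\Phi$. By fullness, they are therefore defined on $\GG$-coloured graphs whose strands are coloured by objects $\Ind A$. Inserting idempotents extends them to all colours. They satisfy the skein relations of $\GG$, and \eqref{eq:closed} gives
\begin{equation}\label{eq:S3}
Z^0(S^3,\Gamma)=\delta_\GG^{-1}\ev_\GG(\Gamma).
\end{equation}

\begin{lem}\label{lem:span}
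If $N$ is a handlebody bounding $\Sigma$, the vectors $\zz(N,\nabla,\Gamma)$ span $\BV(\Sigma)$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a spine of $N$ with one coupon and with legs to the marked points. Given a lift $P$ of $\Sigma$, let $Q$ be its pullback to the lateral boundary of $B$. The lifts of $\Gamma$ are then the $|G|$ translates of $P$. By Lemma \ref{lem:fill}, we obtain $\sum_hh\cdot v$ for every $v\in V(\wt\Sigma_P)$.
\end{proof}

\subsection{The correspondence in every genus}
\begin{Thm}\label{thm:genus}
The number $mc$ is admissible for $\GG$, and the associated square root of $\dim\GG$ is $\delta_\GG$. With this central charge, the following hold.
\begin{enumerate}
\item $\langle M,\nabla,\Gamma\rangle_\GG=Z(M,\nabla,\Gamma)$ for every closed connected $M$. In particular, if $M_\varphi$ is the $m$-fold cover given by $\varphi$, with the pulled-back connection, then
\[
\tau_\GG(M)=\frac1{|G|}\sum_{\varphi:\pi_1M\to G}\ee\bigl(\sigma(M_\varphi)-m\sigma(M)\bigr)\,\tau_\CC(M_\varphi).
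\]
\item For $\Sigma$ of any genus, the assignment $[N,\nabla,\Gamma]\mapsto\zz(N,\nabla,\Gamma)$ is an isomorphism
\[
V_\GG(\Sigma;\Ind A_1,\dots,\Ind A_k)\cong\Bigl(\bigoplus_PV(\wt\Sigma_P)\Bigr)^G .
\]
It intertwines the mapping cylinder of a mapping class $f$ with the sum of the mapping cylinders of its lifts $\wt\Sigma_P\to\wt\Sigma_{f_*P}$, taken with the pulled-back connections.
\end{enumerate}
\end{Thm}

\begin{proof}
We first compute $Z^0(S^2\times S^1,b)$, where $\mathrm{pt}\times S^1$ is coloured by $b\in\Irr\GG$. For $b=\mathbf 1$ there are $|G|$ lifts. Each cover is a union of copies of $S^2\times S^1$, and $\sigma=0$ for product connections. So the value is $1$. For general $b$, a meridian of the strand coloured by $a$ can be slid off across $S^2$. Hence
\[
(S^\GG_{ab}/d_b-d_a)\,Z^0(S^2\times S^1,b)=0\quad\text{for all }a.
\]
By modularity, the value is $0$ for $b\neq\mathbf 1$.

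Next fix solid tori $H,H'$ with connections, as in the proof of Lemma \ref{lem:V}. By Lemma \ref{lem:span} and the skein relations,
\[
\zz(H')=\sum_aw_a\,\zz(H,a)
\]
for some scalars $w_a$, where $a\in\Irr\GG$ colours the core. Pair this with the complement of a $0$-framed unknot, containing a meridian coloured by $b$. By \eqref{eq:S3}, the sum $\sum_aw_aS^\GG_{ab}$ is a nonzero multiple of $Z^0(S^2\times S^1,b)$. Since $S^\GG$ is invertible, $w_a$ is proportional to $d_a$. Together with \eqref{eq:sigma}, this gives a constant $w$, independent of $M,K,\Gamma$, such that
\[
Z^0(M_K,\Gamma)=w\,\eta^{-m\sign W_K}Z^0(M,\Gamma\cup K(\Omega_\GG)).
\]
The $0$-framed unknot gives $w=\delta_\GG^{-1}$. The $(+1)$-framed unknot gives $p^+(\GG)=\delta_\GG\eta^m$, which proves the first assertion. Iterating the surgery formula and using \eqref{eq:S3}, we obtain \eqref{eq:tau} for $\GG$. This proves (1).

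For (2), graphs in a handlebody span both spaces, by Lemmas \ref{lem:V}(1) and \ref{lem:span}. The same holds for $-\Sigma$. The two pairings are nondegenerate and agree by (1). Hence the assignment is well defined and bijective. Finally, a lift of the mapping cylinder of $f$ is determined by its restriction $P$ to one end, and its cover is the mapping cylinder of the lift of $f$.
\end{proof}

\subsection{The configuration space}
In this subsection $\CC$ is unitary, $\delta>0$, $m\ge3$ and $n\ge2$. We use the operators $T_{k,j}$ and the Fourier transform $F$ of \cite[\S3]{LR26}.

Let $k\in\BZ/2m$ and $l\in\BZ/2n$ have the same parity. In $S^3\subset\BC^2$, let $E_{k,l}$ be the geodesic arc from $(e^{\pi ik/m},0)$ to $(0,e^{\pi il/n})$. The arcs with even indices form a complete bipartite graph $R$, and those with odd indices form another, $R'$. These are the spines of a Heegaard splitting. Its surface $\Sigma$ has genus $(m-1)(n-1)$, and we take it invariant under the symmetries of $R\cup R'$. Rotating the first coordinate by $2\pi/m$ induces the balanced superelliptic rotation of $\Sigma$.

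Let $\rho$ be the RT representation of $\Mod(\Sigma)$. Let $t_{k,l}$ be the Dehn twist about the meridian of $E_{k,l}$, with the handedness that acts on a strand by $\theta^{-1}$. The map
\[
\psi(z,w)=(e^{-3\pi i/m}\bar z,\ e^{-\pi i/n}w)
\]
reverses the orientation of $S^3$ and exchanges the two handlebodies, so it defines an element of $\Mod(\Sigma)$. It lifts the rotation of the $2n$ branch points by one step.

\begin{Thm}\label{thm:conf}
There is a unitary isomorphism $Conf(\CC)_{m,n}\cong V(\Sigma)$ under which, up to scalars,
\[
T_{2i,j}=\rho(t_{2i,2j}),\qquad T_{2i+1,j}=\rho(t_{2i+1,2j+1}),\qquad F=\rho(\psi).
\]
Consequently, the projective action of $\SMod(\Sigma)$ in \cite[Thm.~4.17]{LR26} extends to the whole of $\Mod(\Sigma)$, and the extension is the RT representation.
\end{Thm}

\begin{proof}
By its definition \cite[\S2.2]{LX19}, $Conf(\CC)_{m,n}$ is spanned by the colourings of $R$, with simple objects $Y_{i,j}$ on the edges $E_{2i,2j}$ and morphisms at the vertices. Send a colouring to its handlebody vector times $\prod d_{Y_{i,j}}^{1/2}$. Up to a constant, this is the standard orthonormal description of $V(\Sigma)$. The operator $T_{2i,j}$ multiplies by $\theta_{Y_{i,j}}^{-1}$, which gives the first formula.

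The form $LL$ of \cite[\S2.3]{LX19} is a constant times the evaluation in $S^3$ of two such vectors. The second is moved to $R'$ by the half-lattice shift $\phi(z,w)=(e^{-\pi i/m}z,e^{\pi i/n}w)$. The antilinear map $\Theta_2$ is induced by the reflection $\vartheta(z,w)=(e^{-2\pi i/m}\bar z,w)$; see \cite[\S3.1]{LX19}. Since $\phi\vartheta=\psi^{-1}$, the form $LL(v,\Theta_2v')$ is a constant times $\langle\rho(\psi)v,v'\rangle$. By \cite[Thm.~3.17]{LR26} it equals $\langle Fv,v'\rangle$. This gives the third formula.

By \cite[Prop.~3.19]{LR26}, $FT_{2i+1,j}F^{-1}$ is proportional to $T_{2m-2i-4,j}$, with the first index read modulo $2m$. Since $\psi(E_{k,l})=E_{-k-3,l-1}$, the second formula follows.

Every operator in \cite[Thm.~4.17]{LR26} is a word in the $T_{k,j}$ and $F$. For $u$ and $\Delta$ this follows from \cite[Thm.~3.17, Prop.~3.15]{LR26}. So each is proportional to the image under $\rho$ of the same word in the $t_{k,l}$ and $\psi$. Up to handedness and the numbering of the sheets, the words defining $T_j,T_j'$ and $\mathcal A_j,\mathcal B_j$ are the lifts of the generating braids given in \cite[Lemmas 6.4, 6.6]{HO}.
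\end{proof}

The surface $\Sigma$ is the cover in Theorem \ref{thm:crossed}(2) for $(A\otimes\bar A)^{\otimes n}$, where $A=(g,\mathbf 1)$ and $g$ is an $m$-cycle. A braid that is not parity-compatible still acts there. It maps this Hom space to that of another ordering of the factors.

\section{Applications}

We first compute the modular data of $\GG$. We then use the twists to characterize $\DD$ and to compare it with permutation orbifolds.

\subsection{Modular data}
Commuting elements $g,h\in G$ define a cover of $\BT$ with monodromy $g$ along $e_1$ and $h$ along $e_2$. Its components are tori $\BR^2/\Lambda_o$, one for each orbit $o$ of $\langle g,h\rangle$. If $o$ consists of $l$ cycles of $g$ of length $k$, then $\Lambda_o$ has a basis $(k,0),(j,l)$. Let $\iota_o:\BT\to\BR^2/\Lambda_o$ be the affine map sending $e_1,e_2$ to this basis. For $x:\{1,\dots,m\}\to\Irr\CC$ invariant under $g$ and $h$, put
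\[
W(g,h,x)=\bigotimes_o\exp\Bigl(-2\pi i\bigl(\Delta_{x_o}-\tfrac c{24}\bigr)\tfrac jk\Bigr)\,\iota_{o*}v_{x_o}.
\]
By Lemma \ref{lem:torus}, this does not depend on the choice of $j$. Let $G_{g,x}$ be the group of elements that commute with $g$ and preserve $x$.

\begin{Thm}\label{thm:data}
The simple objects of $\GG$ are indexed by the $G$-orbits of triples $a=(g,x,\pi)$ with $\pi\in\Irr G_{g,x}$. The isomorphism $V_\GG(\BT)\cong\BV(\BT)$ is $\SL_2(\BZ)$-equivariant, and
\begin{equation}\label{eq:char}
v_a\longmapsto\frac1{|G_{g,x}|}\sum_{z\in G}\ \sum_{h\in G_{g,x}}\chi_\pi(h)\,W(zgz^{-1},zhz^{-1},zx).
\end{equation}
Consequently, with $k_o$ the length of a cycle $o$,
\begin{align}
\theta_a&=\frac{\chi_\pi(g)}{\chi_\pi(1)}\prod_{\text{cycles }o\text{ of }g}\exp2\pi i\Bigl(\frac{\Delta_{x_o}}{k_o}+\frac{c(k_o^2-1)}{24k_o}\Bigr),\label{eq:twist}\\
\frac{S^\GG_{aa'}}{\delta_\GG}&=\frac1{|G_{g,x}||G_{g',x'}|}\sum_z\chi_\pi(zg'z^{-1})\,\chi_{\pi'}(z^{-1}gz)\,\bigl(W(g,zg'z^{-1},x),\,W(zg'z^{-1},g,zx')\bigr).\label{eq:S}
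\end{align}
The sum runs over the $z\in G$ for which both characters are defined, and the pairing is taken after exchanging $e_1$ and $e_2$. In particular, the modular data of $\GG$ are determined by $G$, $c$ and the modular data of $\CC$.
\end{Thm}

\begin{proof}
Let $A=(g,x)$. By adjunction and Theorem \ref{thm:crossed}(1), $\End_\GG(\Ind A)$ has dimension $|G_{g,x}|$. An element $h\in G_{g,x}$ gives an automorphism of $Q$, which extends to $\wt D_A$ by permuting and rotating the discs.

Let $U_h$ be the following coupon. Take the product of $A$ with an interval, and identify one end with $A$ through $h$. Turn the framing of each coloured strand by an angle $2\pi t$ so that it matches at that end, and multiply by $e^{-2\pi i\Delta_yt}$, where $y$ is the colour of the strand. Since $\theta_y=e^{2\pi i\Delta_y}$, the result is independent of the choice of $t$. The angles add under composition, so the $U_h$ multiply as in $G_{g,x}$, up to reversing the order.

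The matrices $\Phi(U_h)$ are nonzero and have disjoint supports. Hence $\End_\GG(\Ind A)\cong\BC[G_{g,x}]$. Induced objects from different $G$-orbits have no common summand, which gives the indexing.

Choose conventions so that the closure of $U_h$ in the solid torus has monodromy $h$ along $e_2$. Label the summands of $\Ind A$ so that this closure equals $\sum_\pi\overline{\chi_\pi(h)}\,v_{(g,x,\pi)}$. The part of its filling belonging to an orbit $o$ is the mapping torus of a rotation. Its interval direction is
\[
(0,l)=(j,l)-\tfrac jk(k,0),
\]
so it is $H_{-j/k}$. Lemma \ref{lem:torus} contributes the factor $\ee(j/k)$. The framing, together with its scalar correction, contributes $e^{-2\pi i\Delta_{x_o}j/k}$. So the filling represents $W(g,h,x)$. Summing over the $|G|$ lifts and using orthogonality of characters gives \eqref{eq:char}.

Equivariance holds because affine maps lift to affine maps. The map $\mathsf T$ sends the cover $(g,h)$ to $(g,hg^{-1})$ and replaces $j$ by $j+l$. Thus
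\[
\mathsf T\,W(g,h,x)=\prod_{\text{cycles }o\text{ of }g}e^{2\pi i(\Delta_{x_o}-c/24)/k_o}\ W(g,hg^{-1},x).
\]
The element $g$ is central in $G_{g,x}$, and $\mathsf Tv_a=\theta_a\ee(-m)v_a$ by Lemma \ref{lem:torus} for $\GG$. Since $m=\sum k_o$, we obtain \eqref{eq:twist}.

Pairing the vectors \eqref{eq:char} for the two solid tori of $S^3$ gives \eqref{eq:S}. On each component of a cover, the pairing is an explicit phase times a matrix entry of the $\SL_2(\BZ)$-representation of Lemma \ref{lem:torus}. This proves the last claim.
\end{proof}

Formula \eqref{eq:char} is Bantay's character formula \cite{Ban98,Ban02}, with the vectors $v_x$ in place of characters. For $G=S_2$, the modular data were found in \cite{LR24}.

\subsection{Uniqueness}
By a \emph{permutation extension} we mean a faithfully graded spherical $G$-crossed braided fusion category $\EE$, together with a $G$-equivariant ribbon equivalence of $\CC^{\boxtimes m}$ with its neutral component. Equivalences must respect this identification, including its equivariant structure, but need not preserve the spherical structure elsewhere.

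By \cite[Thm.~7.12]{ENO}, see also \cite[Cor.~1.2]{GJ}, any two permutation extensions differ by twisting with a unique class $\omega\in H^3(G,\BC^\times)$. Uniqueness requires that the equivariant structure be remembered; compare \cite[Cor.~2.25]{DN}. The twist $\EE^\omega$ is the degreewise product of $\EE$ with $\mathrm{Vec}_G^\omega$.

Let $g\in G$ be an $m$-cycle. A simple object $X\in\EE_g$ has $m$ equivariant structures for $\langle g\rangle$. Their twists have a common $m$-th power, which we call $\theta_X^m$. Define
\[
\gamma(\EE)=\sum_{X\in\Irr\EE_g}d_X^2\,\theta_X^m .
\]
Two spherical structures that agree on the neutral component differ by a character $G\to\{\pm1\}$. This changes neither $d_X^2$ nor $\theta_X^m$, so $\gamma$ is an invariant of the equivalence class.

The twists in the double of $\mathrm{Vec}^{\omega}_{\BZ/m}$ show that $\gamma(\EE^\omega)=\lambda(\omega|_{\langle g\rangle})\gamma(\EE)$, where $\lambda$ is an isomorphism from $H^3(\BZ/m,\BC^\times)$ onto the $m$-th roots of unity \cite[\S2.2]{EG}. By Theorem \ref{thm:crossed}(1) and \eqref{eq:twist},
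\begin{equation}\label{eq:gauss}
\gamma(\DD(\CC,c,S_m))=\mu^{m-1}p^+e^{2\pi ic(m^2-1)/24}\neq0 .
\end{equation}

\begin{lem}\label{lem:coh}
A class $\omega\in H^3(S_m,\BC^\times)$ is trivial if it is trivial on the subgroup generated by an $m$-cycle and on every $S_a\times S_b$ with $a+b=m$ and $a,b\geq1$.
\end{lem}

\begin{proof}
For $m\ge7$, restriction to $S_6$ is injective by Nakaoka stability \cite{Nak}. For $m\le6$, it suffices to restrict to Sylow subgroups. Each of these is intransitive or generated by an $m$-cycle, except for the dihedral subgroup $D_8=\langle r,s\rangle$ of $S_4$, where $r=(1234)$ and $s=(13)$.

The group $H^3(D_8,\BC^\times)=H^4(D_8,\BZ)$ has order $16$ \cite{Han}. Consider its restriction to $\langle r\rangle$, $\langle s\rangle$ and $\langle rs\rangle$, with values in $\BZ/4\oplus\BZ/2\oplus\BZ/2$. The second Chern class of the two-dimensional representation maps to $(\pm1,0,0)$. The squares of the first Chern classes of the two characters with $\chi(s)\ne\chi(rs)$ map to $(*,1,0)$ and $(*,0,1)$. So the restriction is surjective, hence injective. Since $\langle s\rangle$ and $\langle rs\rangle$ are intransitive, $\omega$ is trivial on $D_8$.
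\end{proof}

\begin{Thm}\label{thm:unique}
Let $c\in\BR$, and for each $m\ge1$ let $\EE(m)$ be a permutation extension of $\CC^{\boxtimes m}$ by $S_m$. Suppose that
\begin{enumerate}
\item the restriction of $\EE(a+b)$ to $S_a\times S_b$ is equivalent to $\EE(a)\boxtimes\EE(b)$;
\item $\gamma(\EE(m))=\mu^{m-1}p^+e^{2\pi ic(m^2-1)/24}$.
\end{enumerate}
Then $c$ is admissible, and $\EE(m)\simeq\DD(\CC,c,S_m)$ for all $m$.
\end{Thm}

\begin{proof}
Choose an admissible $c'$. Then $\EE(2)$ is a twist of $\DD(\CC,c',S_2)$, so \eqref{eq:gauss} gives $e^{2\pi ic/8}=\pm e^{2\pi ic'/8}$. Hence $c$ is admissible.

We now use induction on $m$, the case $m=1$ being trivial. Write $\EE(m)\simeq\DD(\CC,c,S_m)^\omega$. By (1), Theorem \ref{thm:crossed}(4) and the induction hypothesis, $\omega$ is trivial on each $S_a\times S_b$. By (2) and \eqref{eq:gauss}, it is trivial on the subgroup generated by an $m$-cycle. Lemma \ref{lem:coh} finishes the proof.
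\end{proof}

\begin{Cor}\label{cor:24}
Up to equivalence, $\DD(\CC,c,G)$ depends only on $c$ modulo $24$. The extensions for $S_2$ and $S_3$ together determine $c$ modulo $24$.
\end{Cor}

\begin{proof}
The first claim follows from Theorem \ref{thm:unique} by restriction to $G$. The second follows from \eqref{eq:gauss} for $m=2,3$.
\end{proof}

\subsection{Permutation orbifolds of conformal nets}
Let $\NN$ be a nontrivial, completely rational, diffeomorphism covariant conformal net of central charge $c$. We use the following results.
\begin{enumerate}
\item[(a)] $\CC=\Rep\NN$ is a unitary modular category, and the tensor product of localized endomorphisms gives $\CC^{\boxtimes m}\simeq\Rep\NN^{\otimes m}$ \cite{KLM}. The twist of an irreducible sector is $e^{2\pi iL_0}$ \cite{GL}.
\item[(b)] The twisted sectors of $\NN^{\otimes m}$ for $G$ form a faithfully graded unitary $G$-crossed braided extension of $\Rep\NN^{\otimes m}$. Its equivariantization is $\Rep((\NN^{\otimes m})^G)$ \cite{Mug05}.
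\item[(c)] For an $m$-cycle $g$, the irreducible $g$-twisted sectors are indexed by $x\in\Irr\CC$ and have squared dimension $\mu^{m-1}d_x^2$. The irreducible summands of their restrictions to the $g$-fixed subnet have conformal weights in
\[
\frac{\Delta_x}m+\frac{c(m^2-1)}{24m}+\frac1m\BZ .
\]
See \cite[\S6]{LX04} and \cite[\S\S6, 8]{KLX}.
\end{enumerate}

\begin{Thm}\label{thm:nets}
The central charge $c$ is admissible for $\CC=\Rep\NN$. For every $G\le S_m$, the $G$-crossed braided category of twisted sectors of $\NN^{\otimes m}$ is equivalent to $\DD(\CC,c,G)$, and
\[
\Rep\bigl((\NN^{\otimes m})^G\bigr)\simeq\GG(\CC,c,G)
\]
as braided fusion categories. In particular, the left side depends only on $\Rep\NN$, on $G\le S_m$, and on $c$ modulo $24$.
\end{Thm}

\begin{proof}
Let $\EE(m)$ be the category in (b) for $S_m$. The equivalence in (a) is strictly equivariant, so $\EE(m)$ is a permutation extension.

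The tensor product of twisted endomorphisms gives a crossed braided functor from $\EE(a)\boxtimes\EE(b)$ to the restriction of $\EE(a+b)$ to $S_a\times S_b$. It is the identity on the neutral components and their actions. Hence it is fully faithful by rigidity, and it is an equivalence because the global dimensions agree. This is condition (1) of Theorem \ref{thm:unique}.

By (c), and by (a) and (b) applied to the $g$-fixed subnet,
\[
\gamma(\EE(m))=\sum_x\mu^{m-1}d_x^2\,\theta_x\,e^{2\pi ic(m^2-1)/24}.
\]
This is condition (2). Theorem \ref{thm:unique} now gives the claim for $S_m$. Restricting to $G$, equivariantizing and applying Corollary \ref{cor:24} completes the proof.
\end{proof}

If $\delta>0$, both sides have positive dimensions, so the equivalence is one of ribbon categories. Theorem \ref{thm:genus} then gives the twisted/untwisted correspondence, in every genus, for the RT theory of the permutation orbifold of $\NN$.

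\end{document}
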